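\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cost}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Criteria for weak-strong uniqueness]{Necessary and sufficient conditions for weak-strong uniqueness of measure-valued solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brenier, De Lellis and Sz\'ekelyhidi proved that a solution of the incompressible Euler equations with strain in $L^1_tL^\infty_x$ is unique among admissible measure-valued solutions. We give a necessary and sufficient condition for this uniqueness, for arbitrary $L^2$ data, by means of a duality formula for the largest possible energy defect. We also show that, up to a logarithmic factor, uniqueness of a conservative solution depends only on how well it can be approximated in $L^2$, at each time separately, by fields of bounded strain.

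A steady flow is unique if and only if a single Osgood integral diverges. On the torus, Osgood's condition on the modulus of continuity and Yudovich's condition on the vorticity turn out to be exact thresholds.
\end{abstract}

\maketitle

\section{Introduction}

The measure-valued solutions of DiPerna and Majda \cite{DM} describe the oscillations and concentrations of approximate solutions to the incompressible Euler equations. Following a remark of Lions \cite{Lions}, Brenier, De Lellis and Sz\'ekelyhidi \cite{BDS} added an energy inequality to the definition. They proved that the resulting admissible solutions coincide with a solution $v$ having the same datum whenever the strain, that is, the symmetric gradient of $v$, lies in $L^1_tL^\infty_x$.

De Rosa, Inversi and Stefani \cite{DIS} replaced $L^\infty_x$ by the Orlicz space $L^{\exp}_x$, provided that both solutions are weak solutions bounded in $L^{2+\sigma}$ for some $\sigma>0$. Similarly, the energy method of Yudovich \cite{Yu} compares his solutions with bounded admissible ones, see \cite{Me}. These arguments do not allow concentrations. Galeati \cite{Ga} showed that in two dimensions the conclusion of \cite{BDS} holds for a residual set of $L^2$ data. In the opposite direction, Mengual \cite{Me} and Cheskidov, Zeng and Zhang \cite{CZZ} found, for each $\alpha<1$, steady flows in $C^\alpha$ which are not unique among admissible weak solutions. Mengual asked whether this happens in every Yudovich space which violates the condition of \cite{Yu}. Non-uniqueness with $L^p$ vorticity is the subject of \cite{Choi,HQSZ2}, and a sharp dichotomy for a family of planar vortex arrays is given in \cite{HQSZ1}.

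In this paper we characterize the solutions for which the conclusion of \cite{BDS} holds. Our first theorem says that the largest energy defect which can develop from a given datum equals the best bound obtainable from the relative energy inequality with smooth forced flows. Uniqueness holds exactly when this number is zero. Our second theorem removes the equation from the criterion. What matters is the least strain needed to approximate $v(t)$ within a given distance in $L^2$. Here the necessary condition and the sufficient one differ by a power of the logarithm of that distance, and we do not know whether this difference can be removed in general. It disappears for steady flows, and for the classes defined by a modulus of continuity or by the growth of the $L^q$ norms of the vorticity. In particular the theorems of \cite{DIS} and \cite{Yu} extend to all admissible measure-valued solutions, and the periodic, measure-valued version of Mengual's question has a positive answer.

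All our non-uniqueness statements concern measure-valued solutions. Demmel and Wiedemann \cite[Section 1.3]{DW} state that a positive energy defect is equivalent to non-uniqueness of admissible weak solutions. We neither use nor prove this.

The duality argument is inspired by Brenier \cite{Br}, who found the dual of the problem of minimizing the time integral of the energy over subsolutions, and by the weighted version of Vorotnikov \cite{Vo}. For us the weight is a further unknown, namely the multiplier of the energy inequality. The recovery of a Reynolds stress from the Hahn--Banach theorem follows Eiter and Lasarzik \cite{EL}, see also \cite{ELW}. The second theorem is proved by comparison with exact classical solutions on many short time intervals, a device which also underlies Isett's gluing technique \cite{Is}. The difficulty is that an $L^2$ error determines no length scale, so that we must regularize at a scale which varies from point to point. Section \ref{s:mv} contains the definitions, and Section \ref{s:main} the statements and the duality argument. The classical solutions are built in Section \ref{s:local}, and the corollaries are proved in Section \ref{s:cor}.

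\section{Measure-valued solutions and relative energy}\label{s:mv}

Let $n\ge2$ and let $\Omega$ be $\R^n$ or $\T^n=\R^n/2\pi\mathbb Z^n$. Functions on $\T^n$ are regarded as periodic functions on $\R^n$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\Omega)$, and $H$ for the divergence-free fields in $L^2$. We fix a radially nonincreasing mollifier $\rho\in C_c^\infty(B_1)$ with $\hat\rho\ge0$, for instance a convolution square, and put $\rho_\ell=\ell^{-n}\rho(\cdot/\ell)$. For $\phi\in H$ let
$$
S\phi=\tfrac12(\nabla\phi+\nabla\phi^T),\qquad
N(\phi)=\inf\{L\ge0:\ S\phi+L\,\Id\ge0\text{ as a distribution}\}.
$$
The functional $N$ is sublinear and weakly lower semicontinuous. Since $S\phi$ is trace-free, in the operator norm we have $N(\phi)\le\|S\phi\|_\infty\le(n-1)N(\phi)$.

As in \cite{BDS}, a generalized Young measure is a triple $(\nu,\nu^\infty,\lambda)$. Here $\nu$ and $\nu^\infty$ are parametrized probability measures on $\R^n$ and $S^{n-1}$, and $\lambda=\lambda_t\otimes dt$ is the concentration measure. Its barycenter and its Reynolds stress are
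$$
u=\langle\nu,\xi\rangle,\qquad
R_t=\langle\nu,(\xi-u)\otimes(\xi-u)\rangle\,dx+\langle\nu^\infty,\theta\otimes\theta\rangle\,\lambda_t .
$$
In these terms the definition of \cite{BDS} reads as follows.

\begin{definition}
The triple is an admissible measure-valued solution on $[0,T]$ with datum $v_0\in H$ if $u:[0,T]\to H$ is weakly continuous,
\begin{equation}\label{e:weak}
(u(t),\Phi(t))-(v_0,\Phi(0))=\int_0^t\Big[(u,\partial_t\Phi)+(S\Phi\,u,u)+\int_\Omega S\Phi:dR_s\Big]ds
\end{equation}
for all $t$ and all divergence-free $\Phi\in C_c^\infty([0,T]\times\Omega)$, and
\begin{equation}\label{e:adm}
\|u(t)\|^2+\tr R_t(\Omega)\le\|v_0\|^2\qquad\text{for a.e. }t.
\end{equation}
We denote by $\A=\A(v_0,T)$ the set of barycenters of these solutions.
\end{definition}

Every pair $(u,R)$ with $R\ge0$ which satisfies \eqref{e:weak} and \eqref{e:adm} comes from such a triple. Indeed, take $\nu=\delta_u$, $\lambda=\tr R$ and $\nu^\infty=\sum_i|b_i|^2\delta_{b_i/|b_i|}$, where the $b_i$ are the nonzero columns of $(dR/d\lambda)^{1/2}$. By density, \eqref{e:weak} extends to $\Phi\in C^1([0,T];H\cap H^k)$ if $k>n/2+1$. By a \emph{solution} we shall mean a field $v\in C([0,T];H)$ which satisfies \eqref{e:weak} with $R=0$. It is \emph{conservative} if $\|v(t)\|$ is constant.

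\begin{definition}
A solution $v$ has the weak-strong uniqueness property if every admissible measure-valued solution on $[0,T]$ with datum $v(0)$ has $\lambda=0$ and $\nu=\delta_v$ almost everywhere.
\end{definition}

Such a solution is necessarily conservative. Indeed $\A$ is not empty (see \cite{BDS}, or the proof of \eqref{e:duality} below), so $v$ is admissible. Then $R_t=\frac1n(\|v_0\|^2-\|v(t)\|^2)\,\Id\,\delta_0$ is also allowed in \eqref{e:weak} and \eqref{e:adm}, and must vanish. For a conservative $v$, \eqref{e:adm} shows that the property is equivalent to $\A=\{v\}$.

For $u,\phi\in H$ with $\|u\|\le\|v_0\|$ define $D(u,\phi)\ge0$ by
$$
D(u,\phi)^2=\|u-\phi\|^2+\|v_0\|^2-\|u\|^2=\|v_0\|^2-2(u,\phi)+\|\phi\|^2 .
$$
The first expression shows that $D$ is $1$-Lipschitz in $\phi$. The next lemma is the relative energy computation of \cite{Lions,BDS}.

\begin{lemma}\label{l:rel}
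Let $u\in\A$, let $I\subset[0,T]$ be a closed interval and let $\phi\in C^1(I;H\cap H^k)$, $k>n/2+1$. Given $\nabla p\in L^2(I\times\Omega)$, set
\begin{equation}\label{e:force}
f=\partial_t\phi+\phi\cdot\nabla\phi+\nabla p .
\end{equation}
Then $D^2=D(u(t),\phi(t))^2$ is absolutely continuous on $I$. If $L(t)>N(\phi(t))$, then
\begin{equation}\label{e:rel1}
\tfrac{d}{dt}D^2\le 2LD^2+\tfrac12\big((S\phi+L\,\Id)^{-1}f,f\big).
\end{equation}
If $f=0$, then
\begin{equation}\label{e:rel2}
-2(n-1)N(\phi)D^2\le\tfrac{d}{dt}D^2\le2N(\phi)D^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=u-\phi$. Since $2S\phi\,\phi=\phi\cdot\nabla\phi+\frac12\nabla|\phi|^2$, we have
\begin{equation}\label{e:alg}
(S\phi\,u,u)=(\phi\cdot\nabla\phi,w)+(S\phi\,w,w).
\end{equation}
Hence \eqref{e:weak} gives
$$
\tfrac{d}{dt}D^2=-2(f,w)-2(S\phi\,w,w)-2\int S\phi:dR_t .
$$
By \eqref{e:adm}, $\|w\|^2+\tr R_t(\Omega)\le D^2$, and \eqref{e:rel2} follows. For \eqref{e:rel1} put $Q=S\phi+L\,\Id$ and use also $-2(f,w)-2(Qw,w)\le\frac12(Q^{-1}f,f)$.
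\end{proof}

\section{Criteria for weak-strong uniqueness}\label{s:main}

To a nonnegative $L\in L^1(0,T)$ we always associate $\Gamma(t)=\int_t^TL(s)\,ds$. A \emph{test flow} consists of a divergence-free $\phi\in C_c^\infty([0,T]\times\Omega)$, a pressure with $\nabla p\in L^2((0,T)\times\Omega)$ and a smooth function $L$ with $L(t)>N(\phi(t))$ on $[0,T]$. With $f$ as in \eqref{e:force}, its cost is
$$
\Cost(\phi,p,L)=e^{2\Gamma(0)}\|\phi(0)-v_0\|^2+\frac12\int_0^Te^{2\Gamma}\big((S\phi+L\,\Id)^{-1}f,f\big)\,dt .
$$

\begin{theorem}\label{t:dual}
For every $v_0\in H$ and $T>0$,
\begin{equation}\label{e:duality}
\max_{u\in\A}\big(\|v_0\|^2-\|u(T)\|^2\big)=\inf\Cost(\phi,p,L),
\end{equation}
where the infimum is over all test flows. It vanishes if and only if $v_0$ is the datum of a solution on $[0,T]$ with the weak-strong uniqueness property.
\end{theorem}

The next criterion involves neither time derivatives nor a pressure. For $v\in H$ and $\delta>0$ let
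$$
K(v,\delta)=\min\{N(\phi):\ \phi\in H,\ \|\phi-v\|\le\delta\}.
$$
This is finite by mollification, attained by weak compactness, and nonincreasing in $\delta$. Given $\beta\ge0$, we say that a solution $v$ satisfies $(O_\beta)$ if for every $\eps>0$ there is a nonnegative $L\in L^1(0,T)$ such that
\begin{equation}\label{e:O}
K\big(v(t),\,\eps\,(1+\Gamma(t))^{-\beta}e^{-\Gamma(t)}\big)\le L(t)\qquad\text{for a.e. }t.
\end{equation}
Thus $(O_0)$ says that the scalar equation $y'=yK(v(t),y)$ has arbitrarily small positive supersolutions. Under the hypothesis of \cite{BDS} one can take $L(t)=N(v(t))$ for all $\eps$ and $\beta$.

\begin{theorem}\label{t:main}
Let $v$ be a solution on $[0,T]$.
\begin{itemize}
\item[(a)] If $v$ is conservative and satisfies $(O_7)$, it has the weak-strong uniqueness property.
\item[(b)] If $v$ has the weak-strong uniqueness property, it is conservative and satisfies $(O_0)$.
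\end{itemize}
\end{theorem}

The exponent $\beta$ plays no role in the following consequences. We write $\int_0\dots=\infty$ for divergence at the origin.

\begin{corollary}\label{c:osgood}
Let $v$ be a conservative solution with $K(v(t),\delta)\le a(t)\kappa(\delta)$ for $0<\delta<\delta_1$, where $a\in L^1(0,T)$, $\kappa$ is positive and nonincreasing, and $\int_0\frac{d\delta}{\delta\kappa(\delta)}=\infty$. Then $v$ has the weak-strong uniqueness property. A nonconstant steady solution $v\in H$ has this property if and only if
\begin{equation}\label{e:steady}
\int_0\frac{d\delta}{\delta\,K(v,\delta)}=\infty .
\end{equation}
\end{corollary}

A \emph{modulus} is a continuous, concave, strictly increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. Below, $\Theta:[1,\infty)\to[1,\infty)$ is nondecreasing and $L^{\exp}$ is the Orlicz space of $e^s-1$.

\begin{corollary}\label{c:classes}
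A solution $v$ has the weak-strong uniqueness property in each of the following cases.
\begin{itemize}
\item[(i)] There are a modulus with $\int_0dr/\omega(r)=\infty$, a function $a\in L^1(0,T)$ and $\alpha>0$ such that
\begin{gather}
(v(t,x)-v(t,y))\cdot(x-y)\ge-a(t)\,|x-y|\,\omega(|x-y|)\quad\text{a.e.},\label{e:oneside}\\
\sup_t\|v(t,\cdot+h)-v(t)\|\le C\omega(|h|)^\alpha\quad\text{for }|h|\le1.\label{e:L2mod}
\end{gather}
\item[(ii)] $v$ is conservative and $Sv\in L^1(0,T;L^{\exp})$.
\item[(iii)] $\sup_t\|\curl v(t)\|_{L^q}\le C\Theta(q)$ for all $q\ge2$, where $\int^\infty\frac{dq}{q\Theta(q)}=\infty$.
\end{itemize}
\end{corollary}

The strong solutions of \cite{DIS} are shown there to be conservative, so (ii) contains the uniqueness theorem of that paper. Condition \eqref{e:L2mod} holds if $v$ is bounded in some $H^s$ with $s>0$. It also holds if $v$ has modulus of continuity $C\omega$, uniformly in time, and is periodic or compactly supported.

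\begin{corollary}\label{c:sharp}
In each of the following classes there is a steady solution $v\in H$ without the weak-strong uniqueness property.
\begin{itemize}
\item[(i)] Fields with modulus of continuity $C\omega$, where $\omega$ is any modulus with $\int_0dr/\omega(r)<\infty$. Here $\Omega=\T^n$, or else $\Omega=\R^n$ with $n$ even or $n=3$, and $v$ has compact support.
\item[(ii)] Fields on $\R^n$, with $n$ even or $n=3$, with modulus of continuity $C\omega$, where $\omega$ is any modulus with $\omega(r)/r\to\infty$ as $r\to0$.
\item[(iii)] Fields on $\T^2$ with $\|\curl v\|_{L^q}\le C\Theta(q)$ for all $q\ge2$, for any $\Theta$ with $\int^\infty\frac{dq}{q\Theta(q)}<\infty$.
\end{itemize}
\end{corollary}

By (ii), condition \eqref{e:L2mod} cannot be dropped on the whole space: there, no modulus weaker than the Lipschitz one suffices by itself.

\begin{proof}[Proof of Theorem \ref{t:dual}]
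Let $E=\|v_0\|^2$ and let $c_*$ be the infimum in \eqref{e:duality}. Integrating \eqref{e:rel1} we obtain, for every $u\in\A$ and every test flow,
\begin{equation}\label{e:upper}
e^{2\Gamma(t)}D(u(t),\phi(t))^2\le\Cost(\phi,p,L)\qquad\text{for }0\le t\le T.
\end{equation}
In particular $E-\|u(T)\|^2\le c_*$. We now construct $u\in\A$ for which equality holds.

Let $Y$ be the convex cone of pairs $y=(\Phi,\mu)$, where $\Phi\in C_c^\infty([0,T]\times\Omega)$ is divergence-free and $\mu$ is smooth with $\mu(t)>N(\Phi(t))$ on $[0,T]$. For $(u,z)$ in the Hilbert space $X=L^2(0,T;H)\times H$ set
\begin{align*}
\mathcal L(\Phi)&=(v_0,\Phi(0))-(z,\Phi(T))+\int_0^T\big[(u,\partial_t\Phi)+(S\Phi\,u,u)\big]dt,\\
J(u,z;y)&=E-\|z\|^2-2\mathcal L(\Phi)+2\int_0^T\mu\,(E-\|u\|^2)\,dt .
\end{align*}
Given $y\in Y$, put $m=1+2\int_t^T\mu$, $\phi=\Phi/m$ and $L=\mu/m$. Then $L>N(\phi)$, $m'=-2Lm$ and $m=e^{2\Gamma}$. Let $w=u-\phi$, $Q=S\phi+L\,\Id$ and $f_0=\partial_t\phi+\phi\cdot\nabla\phi$. By \eqref{e:alg},
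$$
(u,\partial_t\Phi)+(S\Phi\,u,u)-\mu(E-\|u\|^2)=\tfrac12\tfrac{d}{dt}\big[m(\|\phi\|^2+E)\big]+m\big[(f_0,w)+(Qw,w)\big],
$$
and therefore
$$
J=m(0)\|\phi(0)-v_0\|^2-\|z-\phi(T)\|^2-2\int_0^Tm\big[(f_0,w)+(Qw,w)\big]dt .
$$
The matrix $Q$ is bounded and uniformly positive. So $J(\cdot\,;y)$ is continuous and concave on $X$, and tends to $-\infty$ at infinity. At its maximum point $z=\phi(T)$, and $f_0+2Qw$ is orthogonal to $H$ for a.e.\ $t$. Thus $f_0+2Qw=-\nabla p$ for some $p$, that is, $f=-2Qw$. It follows that
$$
\max_XJ(\cdot\,;y)=\Cost(\phi,p,L)\ge c_* .
$$

The sets $X_y=\{J(\cdot\,;y)\ge c_*\}$ are thus nonempty and weakly compact. Given $y_1,\dots,y_k\in Y$, take a closed ball containing every $X_{y_i}$. Since $J$ is affine in $y$, this ball contains $X_y$ for each $y$ in the convex hull of the $y_i$. The minimax theorem for concave-convex functions on compact convex sets, applied to the ball and the hull, gives a point common to all the $X_{y_i}$. By compactness there is $(u,z)$ with $J(u,z;y)\ge c_*$ for all $y\in Y$. Replacing $y$ by $sy$ and letting $s\to0$ and $s\to\infty$, we find
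$$
E-\|z\|^2\ge c_*,\qquad \mathcal L(\Phi)\le\int_0^T\mu\,(E-\|u\|^2)\,dt\quad\text{for all }(\Phi,\mu)\in Y .
$$
The choice $\Phi=0$ shows that $\|u\|^2\le E$ a.e. Letting $\mu$ tend uniformly to $N(\Phi)$ we get $\mathcal L(\Phi)\le P(S\Phi)$, where
$$
P(B)=\int_0^T\|B(t)_-\|_\infty\,(E-\|u(t)\|^2)\,dt
$$
and $B_-$ is the negative part of $B$. The functional $P$ is sublinear and bounded on the symmetric matrix fields in $C_0([0,T]\times\Omega)$. The inequality, applied to $\pm\Phi$, shows that $\mathcal L(\Phi)$ depends only on $S\Phi$. By the theorems of Hahn--Banach and Riesz there is a symmetric matrix measure $R$ with
$$
\mathcal L(\Phi)=-\int S\Phi:dR,\qquad -\int B:dR\le P(B)\quad\text{for all }B .
$$
Taking $B\ge0$ gives $R\ge0$. Taking $B=-\chi(t)\chi_1(x)\Id$ with $\chi\ge0$ and $0\le\chi_1\le1$ gives $R=R_t\otimes dt$ and \eqref{e:adm}. The first identity then shows that $u$ has a weakly continuous representative which satisfies \eqref{e:weak} and $u(T)=z$. This proves \eqref{e:duality}.

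If $v$ has the weak-strong uniqueness property, it is conservative and $\A=\{v\}$, so $c_*=0$. Conversely, let the costs of a sequence of test flows tend to zero. By \eqref{e:upper}, every $u\in\A$ is the limit of their velocities in $C([0,T];H)$ and satisfies $\|u(t)\|^2=E$. So $\A$ has a single element, and $R=0$ by \eqref{e:adm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(b)]
We know that $v$ is conservative. By Theorem \ref{t:dual} there is a test flow of cost at most $\eps^2$. Then \eqref{e:upper} gives $\|v(t)-\phi(t)\|\le\eps e^{-\Gamma(t)}$, while $N(\phi(t))\le L(t)$.
\end{proof}

\section{Classical solutions near a field of bounded strain}\label{s:local}

The proof of Theorem \ref{t:main}(a) rests on the following statement. No length scale appears in it, and the bound on $N$ is almost preserved.

\begin{proposition}\label{p:local}
There are $C$ and $\delta_0>0$, depending only on $n$, with the following property. Let $\phi\in H$ and $L>0$ satisfy $N(\phi)\le L$. Let $0<\delta<\delta_0$ and $\Lambda=\log(1/\delta)$. Then the Euler equations have a solution $\psi$ on $|t|\le L^{-1}\Lambda^{-5}$, of class $C^1_tH^k_x$ for every $k$, such that
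$$
\|\psi(0)-\phi\|\le C\delta\|\phi\|,\qquad N(\psi(t))\le(1+C\Lambda^{-2})L .
$$
\end{proposition}

\begin{proof}
By the symmetry $\psi\mapsto L\psi(Lt,x)$ we may take $L=1$, and we may assume $\phi\ne0$. Let $M$ be the centered Hardy--Littlewood maximal operator on $\R^n$ and let $U(x,s)=e^{s\Delta}\phi(x)$. Then $SU\ge-\Id$. We have $|S\phi|\le n-1$ and
$$
\partial_j\partial_kU^i=\partial_j(SU)_{ik}+\partial_k(SU)_{ij}-\partial_i(SU)_{jk}.
$$
Hence the usual bounds on the heat kernel give
\begin{equation}\label{e:heat}
|\nabla^kU|\le C_ks^{(1-k)/2}\quad(k\ge2),\qquad|\nabla^kU|\le C_ks^{-k/2}M\phi\quad(k\ge0).
\end{equation}
Integrating $\partial_sU=\Delta U$ we get $|U-\phi|\le C\sqrt s$. In particular $\phi$ is continuous and bounded.

\smallskip
\emph{Step 1: a length scale at each point.} The function
$$
W_0(x)=\sup_y\big(|\phi(y)|-|x-y|\big)
$$
is bounded and $1$-Lipschitz, and $|\phi|\le W_0\le CM\phi$. To see the last inequality, suppose $|x-y|<|\phi(y)|$ and take $\sqrt s=c|\phi(y)|$ with $c$ small. Then $|\phi(y)|\le2|U(y,s)|\le CM\phi(x)$, because $|x-y|\le C\sqrt s$.

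Put $W_*=(M(W_0^{7/4}))^{4/7}$. Then $W_*\ge W_0$, and $W_*$ is $1$-Lipschitz by Minkowski's inequality. The maximal theorem gives $\|W_*\|\le C\|\phi\|$. The theorem of Coifman and Rochberg \cite{CR} states that $M((Mg)^\theta)\le C(n,\theta)(Mg)^\theta$ for $0<\theta<1$, whenever $Mg$ is finite a.e. With $\theta=6/7$ it gives $M(W_*^{3/2})\le CW_*^{3/2}$.

Choose $\eta>0$ so small that $\|\min(\eta,M\phi)\|\le\delta\|\phi\|$. Set $W_1=\max(W_*,\eta)$ and
$$
W=\sum_{j\in\mathbb Z}2^{j+1}\rho_{2^{j-2}}*\mathbf 1_{\{2^{j-1}<W_1<2^{j+2}\}} .
$$
The $j$-th term equals $2^{j+1}$ where $2^j\le W_1<2^{j+1}$, and it vanishes unless $2^{j-2}\le W_1\le2^{j+3}$. So $W$ is smooth and $W_1\le W\le CW_1$. With constants independent of $\eta$,
\begin{equation}\label{e:W}
|\nabla^kW|\le C_kW^{1-k},\qquad M(W^{3/2})\le CW^{3/2},\qquad M\phi\le CW .
\end{equation}

\smallskip
\emph{Step 2: the initial datum.} Let $h=\delta W$ and $\sigma=h^2$. Summing over $j$, define
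$$
\psi_0^i=U^i+(\partial_jU^i-\partial_iU^j)\,\partial_j\sigma ,
$$
where $U$ and its derivatives are evaluated at $(x,\sigma(x))$. Since the bracket is antisymmetric and $\dv U=0$,
$$
\dv\psi_0=(\partial_sU-\Delta U)\cdot\nabla\sigma=0 .
$$
By \eqref{e:W}, $|\nabla^k\sigma|\le C_k\delta^kh^{2-k}$. By \eqref{e:heat} and \eqref{e:W},
$$
|\nabla U(x,\sigma)|\le|\nabla U(x,W^2)|+C\int_\sigma^{W^2}\frac{ds}s\le C\Lambda,
$$
and $|\nabla^kU(x,\sigma)|\le C_kh^{1-k}$ for $k\ge2$. Using the chain rule and $\delta\Lambda\le1$ we obtain
\begin{equation}\label{e:datum}
|\psi_0-\phi|\le C\min(h,M\phi),\quad|\nabla\psi_0-(\nabla U)(x,\sigma)|\le C\delta,\quad|\nabla^2\psi_0|\le C/h .
\end{equation}
As $\min(h,M\phi)\le C\delta W_*+C\min(\eta,M\phi)$, it follows that
$$
\|\psi_0-\phi\|\le C\delta\|\phi\|,\qquad N(\psi_0)\le1+C\delta .
$$
The function $W$ lies between two positive constants. So each derivative of $\psi_0$ is bounded by a multiple of $M\phi$, and $\psi_0\in H^k$ for every $k$. By the classical local theory (see e.g.\ \cite[Chapter 3]{MB}) there is a solution $\psi$ with datum $\psi_0$, of class $C^1_tH^k_x$ for every $k$, which persists as long as $\|\nabla\psi\|_\infty$ stays bounded.

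Define the seminorm
$$
[g]=\sup_{x\ne y}W(x)^{1/2}\,\frac{|g(x)-g(y)|}{|x-y|^{1/2}}
$$
and consider the bounds
\begin{equation}\label{e:boot}
|\psi|\le A\Lambda W,\qquad|\nabla\psi|\le A\Lambda,\qquad[\nabla\psi]\le A/\delta .
\end{equation}
By \eqref{e:datum} they hold at $t=0$ with some $A=A_0(n)$. For the third one, use the bound on $\nabla^2\psi_0$ if $|x-y|\le cW(x)$, in which case $W$ is comparable to $W(x)$ on the segment from $x$ to $y$. Otherwise use the bound on $\nabla\psi_0$.

\smallskip
\emph{Step 3: the pressure.} We claim that \eqref{e:boot} with $A=4A_0$ implies
\begin{equation}\label{e:press}
|\nabla p|\le C\Lambda^2W,\qquad|\nabla^2p|\le C\Lambda^3,\qquad[\nabla^2p]\le C\Lambda/\delta .
\end{equation}
Fix $x_0$ and replace $(\psi,W,p)$ by $(r^{-1}\psi,r^{-1}W,r^{-2}p)(x_0+r\,\cdot)$. This preserves \eqref{e:boot}, \eqref{e:press} and the first two bounds in \eqref{e:W}. With $r=cW(x_0)$ and $c$ small, the new $W$ is comparable to $1$ on $B_4$, and $W(y)\le C(1+|y|)$ everywhere. The function $g=\partial_i\psi^j\partial_j\psi^i=-\Delta p$ satisfies $|g|\le C\Lambda^2$ and $\|g\|_{C^{1/2}(B_4)}\le C\Lambda/\delta$.

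Let $G$ be the fundamental solution of $-\Delta$ on $\R^n$, and let $\chi\in C_c^\infty(B_1)$ be radial and equal to $1$ near the origin. Then
$$
\nabla p=\nabla(\chi G)*g+\nabla\partial_i\partial_j\big((1-\chi)G\big)*(\psi^i\psi^j).
$$
Both kernels are integrable, so the formula also holds in the periodic case, as one sees from the Fourier coefficients. On $B_2$ the second term and its first two derivatives are bounded by
$$
C\Lambda^2\int\frac{W^2\,dy}{(1+|y|)^{n+1}}\le C\Lambda^2\int\frac{W^{3/2}\,dy}{(1+|y|)^{n+1/2}}\le C\Lambda^2M(W^{3/2})(0)\le C\Lambda^2 .
$$
The first term is bounded by $C\Lambda^2$. Its gradient at the origin is bounded by
$$
C\int_{B_1}\frac{|g(y)-g(0)|}{|y|^n}\,dy\le C\int_0^1\min\Big(\Lambda^2,\frac{\Lambda s^{1/2}}{\delta}\Big)\frac{ds}s\le C\Lambda^3 .
$$
Since $x_0$ is arbitrary, the first two bounds in \eqref{e:press} follow. By the Schauder estimate, the gradient of the first term has norm at most $C\Lambda/\delta$ in $C^{1/2}(B_1)$. This controls the H\"older quotient of $\nabla^2p$ between $0$ and $y\in B_1$. For $|y|\ge1$ the quotient is at most $C\Lambda^3\le C\Lambda/\delta$. The claim is proved.

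\smallskip
\emph{Step 4: propagation.} Suppose that \eqref{e:boot} holds with $A=4A_0$ on $[0,t]$, where $t\le\Lambda^{-5}$. Let $Z$ be the flow of $\psi$ on $\R^n$. The time derivatives of $\log W(Z(x))$ and $\log|Z(x)-Z(y)|$ are bounded by $C\Lambda$. Hence composition with $Z$ or $Z^{-1}$ changes $\|g/W\|_\infty$ and $[g]$ by a factor at most $1+C\Lambda^{-4}$. Now integrate
$$
\partial_t(\psi\circ Z)=-(\nabla p)\circ Z,\qquad\partial_t\big((\nabla\psi)\circ Z\big)=-\big((\nabla\psi)^2+\nabla^2p\big)\circ Z
$$
and use \eqref{e:press} together with $[(\nabla\psi)^2]\le C\Lambda/\delta$. We find that \eqref{e:boot} holds on $[0,t]$ with
$$
A=(1+C\Lambda^{-4})(A_0+C\Lambda^{-3})\le2A_0,
$$
provided $\delta_0$ is small. The norms in \eqref{e:boot} are continuous in time, because $W$ lies between positive constants. Therefore $\psi$ exists and satisfies \eqref{e:boot} up to time $\Lambda^{-5}$. The second equation above also gives $|(\nabla\psi)\circ Z-\nabla\psi_0|\le C\Lambda^{-2}$, whence $N(\psi(t))\le1+C\Lambda^{-2}$. Negative times are treated in the same way.
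\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
Constants now depend on $n$ and $\|v_0\|$. Let $u\in\A$ and $d(t)=D(u(t),v(t))$, so that $d(0)=0$. Fix $\eps<\min(\delta_0,e^{-1})$ and take $L$ as in \eqref{e:O} with $\beta=7$. For integers $k\ge1$ set
$$
\eps_k=\eps k^{-7}e^{1-k},\qquad\Lambda_k=\log(1/\eps_k),\qquad m_k=\lceil\Lambda_k^5\rceil .
$$
Note that $k\le\Lambda_k\le8k\log(1/\eps)$. Divide $[0,T]$ into finitely many consecutive intervals $J_{k_0},\dots,J_1$ such that $k-1\le\Gamma\le k$ on $J_k$. Then $K(v(t),\eps_k)\le L(t)$ a.e.\ on $J_k$. Divide each $J_k$ into at most $m_k$ intervals $I$ with $\int_IL\le1/m_k$.

Consider one of these intervals, $I=[t_0,t_1]\subset J_k$, and put $L_I=(m_k|I|)^{-1}$. The mean of $L$ on $I$ is at most $L_I$. So there are $s\in I$ and $\phi\in H$ with $\|\phi-v(s)\|\le\eps_k$ and $N(\phi)\le L_I$. Apply Proposition \ref{p:local} with $\delta=\eps_k$ and initial time $s$. Since $|I|\le L_I^{-1}\Lambda_k^{-5}$, we obtain a classical solution $\psi$ on the whole of $I$ with
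$$
\|\psi(s)-v(s)\|\le C\eps_k,\qquad\int_IN(\psi)\,dt\le\frac{1+Ck^{-2}}{m_k}.
$$
As $v$ is conservative, $v\in\A$ and $D(v,\psi)=\|v-\psi\|$. The two inequalities in \eqref{e:rel2} therefore give $\|v-\psi\|\le C\eps_k$ on $I$. Next apply the upper bound in \eqref{e:rel2} to $u$, and recall that $D$ is $1$-Lipschitz in its second argument. This yields
$$
d(t)\le\exp\Big(\frac{1+Ck^{-2}}{m_k}\Big)\,d(t_0)+C\eps_k\qquad\text{for }t\in I.
$$
We iterate over all the intervals. An error made in $J_k$ is afterwards multiplied by at most $\exp\sum_{j\le k}(1+Cj^{-2})\le Ce^k$. Hence
$$
\sup_td(t)\le C\sum_km_k\eps_ke^k\le C\eps\log^5(1/\eps)\sum_kk^{-2}.
$$
Letting $\eps\to0$ we conclude that $u=v$.
\end{proof}

\section{Moduli of continuity and Yudovich classes}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:osgood}]
Replacing $\kappa(\delta)$ by its mean over $[\delta/2,\delta]$, we may assume that $\kappa$ is continuous. For $\eps<\delta_1$ define $\Gamma$ by
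$$
\int_0^{\Gamma(t)}\frac{d\gamma}{\kappa(\eps e^{-8\gamma})}=\int_t^Ta(s)\,ds .
$$
This is possible because the integral on the left diverges at infinity. Then $L=-\Gamma'=a\,\kappa(\eps e^{-8\Gamma})$ is integrable. Since $(1+\Gamma)^{-7}e^{-\Gamma}\ge e^{-8\Gamma}$, it satisfies \eqref{e:O} with $\beta=7$, and Theorem \ref{t:main}(a) applies.

If $v$ is steady and nonconstant, then $N(v)>0$, so $K(v,\delta)>0$ for small $\delta$. The sufficiency of \eqref{e:steady} is the case $\kappa=K(v,\cdot)$. Conversely, suppose $(O_0)$ holds. Then $y=\eps e^{-\Gamma}$ satisfies $y'\ge yK(v,y)$, so that
$$
\int_0^\eps\frac{d\delta}{\delta K(v,\delta)}\ge T
$$
for every small $\eps$. This implies \eqref{e:steady}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:classes}]
For small $\ell$ let $v_\ell=v*\rho_\ell$ and $e_\ell(t)=\|v\|^2-\|v_\ell\|^2$. The matrix $(v\otimes v)_\ell-v_\ell\otimes v_\ell$ is a covariance, hence nonnegative, and its trace has integral $e_\ell$. From this and $0\le\hat\rho\le1$ we get
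\begin{equation}\label{e:el}
\|v-v_\ell\|^2\le e_\ell\le\sup_{|h|\le\ell}\|v(\cdot+h)-v\|^2 .
\end{equation}
In particular $K(v,\delta)\le\|Sv_\ell\|_\infty$ whenever $\delta^2\ge e_\ell$. Mollifying the equation as in \cite{CET}, we also get
\begin{equation}\label{e:flux}
\Big|\frac d{dt}\|v_\ell\|^2\Big|=2\Big|\int Sv_\ell:\big((v\otimes v)_\ell-v_\ell\otimes v_\ell\big)\Big|\le2\|Sv_\ell\|_\infty\,e_\ell .
\end{equation}

(i) For a.e.\ $t$ and $x$ consider $g(z)=z\cdot(v(x+z)-v(x))$. The fields $z\mathbf 1_{B_\ell}$ and $z\rho_\ell(z)$ are gradients of compactly supported functions. Since $\dv v=0$, integration by parts gives
$$
\int_{B_\ell}g\,dz=0,\qquad\int\nabla^2\rho_\ell(z)\,g(z)\,dz=2Sv_\ell(x).
$$
By the first identity and \eqref{e:oneside}, $\int_{B_\ell}|g|\le Ca\,\ell^{n+1}\omega(\ell)$. By the second, $\|Sv_\ell\|_\infty\le Ca\,\omega(\ell)/\ell$. Moreover $e_\ell\le C\omega(\ell)^{2\alpha}$. The divergence of $\int_0dr/\omega$ forces $\liminf_{\ell\to0}\omega(\ell)^{1+2\alpha}/\ell=0$, so $v$ is conservative by \eqref{e:flux}. Now define $\kappa$ by $\kappa(C\omega(\ell)^\alpha)=\omega(\ell)/\ell$. Corollary \ref{c:osgood} applies, because $\frac{d\delta}{\delta\kappa}=\alpha\ell\omega'\omega^{-2}d\ell$ and
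$$
\int_r^1\frac{\ell\,\omega'(\ell)}{\omega(\ell)^2}\,d\ell\ge\int_r^1\frac{d\ell}{\omega(\ell)}-\frac1{\omega(1)}\to\infty\qquad\text{as }r\to0.
$$

(ii) Let $a(t)=\|Sv(t)\|_{L^{\exp}}$. Jensen's inequality gives $e^{|Sv_\ell|/a}-1\le C\ell^{-n}$, so $\|Sv_\ell\|_\infty\le Ca\log(1/\ell)$. As $v$ is conservative, \eqref{e:flux} becomes $|e_\ell'|\le C_1a\log(1/\ell)\,e_\ell$. Divide $[0,T]$ into finitely many intervals on which $C_1\int a\le1$. Each contains a time $s$ with $a(s)<\infty$. At that time $Sv\in L^2$, so $v\in H^1$ and $e_\ell(s)\le C\ell^2$. By Gronwall's lemma $e_\ell\le C\ell$ on $[0,T]$. Thus $K(v(t),\delta)\le Ca(t)\log(1/\delta)$ for small $\delta$, and Corollary \ref{c:osgood} applies.

(iii) The Calder\'on--Zygmund inequality gives $\|\nabla v\|_{L^q}\le Cq\Theta(q)$ for $q\ge2$. Hence $e_\ell\le C\ell^2$ and $\|Sv_\ell\|_\infty\le C\ell^{-n/q}q\Theta(q)$. The choice $q=n$ and \eqref{e:flux} show that $v$ is conservative. The choice $\ell=e^{-q}$ gives $K(v(t),Ce^{-q})\le Cq\Theta(q)$, and Corollary \ref{c:osgood} applies again.
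\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sharp}]
In each case we show that the integral in \eqref{e:steady} converges. The first two examples are arrays of disjoint vortices; compare \cite{HQSZ1}.

Let $V\ne0$ be a smooth steady solution supported in $B_1$. For even $n$ take $V=b(|x|)Jx$, where $J$ is orthogonal and antisymmetric. For $n=3$ such a solution exists by Gavrilov's theorem \cite{Gav}. Writing $SV=S\phi+S(V-\phi)$ and integrating by parts, we find
$$
\int SV:SV\le C\big(N(\phi)+\|\phi-V\|_{L^2(B_1)}\big).
$$
So there is $c>0$ such that $N(\phi)\le c$ implies $\|\phi-V\|_{L^2(B_1)}\ge c$.

Let $v$ be the sum over $k\ge1$ of $n_k$ translates of $L_kr_kV(\cdot/r_k)$, placed in pairwise disjoint balls, and put $s_k=n_k^{1/2}L_kr_k^{1+n/2}$. If $\sum s_k^2<\infty$, then $v\in H$ is a steady solution. If $L_k\le\omega(r_k)/r_k$, the increments of each summand are at most $CL_k\min(|x-y|,r_k)\le C\omega(|x-y|)$. As the supports are disjoint, $v$ then has modulus of continuity $C\omega$. By scaling the previous observation,
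$$
K(v,\delta)\ge cL_k\qquad\text{for }\delta<cs_k .
$$
Hence the integral in \eqref{e:steady} converges as soon as $\sum1/L_k<\infty$ and $s_k$ is bounded below by a geometric sequence.

(i) Take $r_k=2^{-k}$, $n_k=1$ and $L_k=\omega(r_k)/r_k$. The balls fit in a bounded set, and also in $\T^2$ if $n=2$. An example on $\T^2$ gives one on $\T^n$, since measure-valued solutions extend trivially in the remaining variables.

(ii) Take $L_k=k^2$. Choose $r_k$ so small that $L_k\le\omega(r_k)/r_k$ and $L_kr_k^{1+n/2}\le2^{-k}$. Then choose $n_k$ so that $2^{-k}\le s_k\le2^{1-k}$.

(iii) We use a singular version of the Bahouri--Chemin flow \cite{BC}. Steady states of this type were studied by Elgindi and Huang \cite{EH}. First replace $\Theta$ by the smaller function $\tilde\Theta(q)=\inf_{r\ge1}\Theta(r)\max(1,q/r)$. Since
$$
\frac1{\tilde\Theta(2^k)}\le\sum_{j=0}^k\frac{2^{j+1-k}}{\Theta(2^j)},
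$$
the integral in the hypothesis remains finite. We may thus assume that $\Theta$ is continuous and that $\Theta(sq)\le s\Theta(q)$ for $s\ge1$.

Let $F(s)=\Theta(\log(e+1/s))$ and $\Psi_*=\frac12\sin x_1\sin x_2$. On the square $(0,\pi)^2$, every $\Psi\ge\Psi_*$ satisfies
\begin{equation}\label{e:F}
\|F(\Psi)\|_{L^q}\le\Theta(q)\,\big\|1+q^{-1}\log(e+1/\Psi_*)\big\|_{L^q}\le C\Theta(q).
\end{equation}
Consider the map $\Psi\mapsto(-\Delta)^{-1}F(\Psi)$, with zero boundary values, on the set $\{\Psi\in C([0,\pi]^2):\Psi\ge\Psi_*\}$. It preserves this set because $F\ge1\ge-\Delta\Psi_*$. It is continuous by dominated convergence. By \eqref{e:F} and odd reflection its image is bounded in $W^{2,q}$. So Schauder's theorem gives a fixed point $\Psi$.

Extend $\Psi$ to $\T^2$ as an odd function of each variable, and set $v=\nabla^\perp\Psi$ and $\zeta=-\Delta\Psi=\operatorname{sgn}(\Psi)F(|\Psi|)$. By \eqref{e:F}, $v$ is in the required class. It is a steady solution because
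$$
v\cdot\nabla v=\nabla\Big(\frac{|v|^2}2+\int_0^{|\Psi|}F(s)\,ds\Big).
$$
In $B_1$ the function $\Psi$ differs from the Newtonian potential of $\zeta\mathbf 1_{B_1}$ by a harmonic function. Hence, for $r<1/2$ and a constant $c_0$,
$$
\frac1{|B_r|}\int_{B_r}\partial_1\partial_2\Psi=c_0+\frac1\pi\int_{r<|y|<1}\frac{y_1y_2}{|y|^4}\,\zeta(y)\,dy .
$$
The integrand is nonnegative. Since $|\Psi(y)|\le C|y|$, for large $q$ we have $|\zeta|\ge c\Theta(q)$ on $e^{-q}<|y|<e^{-q/2}$. Take $\ell=e^{-q}$. The kernel $\rho_\ell$ is an average of normalized indicators of balls $B_r$ with $r\le\ell$, so for every $\phi\in H$
$$
cq\Theta(q)-C\le|Sv_\ell(0)|\le N(\phi)+C\ell^{-2}\|v-\phi\| .
$$
Therefore $K(v,e^{-2q})\ge\frac c2q\Theta(q)$ for large $q$, and the integral in \eqref{e:steady} converges.
\end{proof}

\end{document}
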